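\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb}

\newtheorem{theo}{Theorem}
\renewcommand{\thetheo}{\Alph{theo}}
\numberwithin{equation}{section}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{thm}[equation]{Theorem}
\theoremstyle{definition}
\newtheorem{rem}[equation]{Remark}

\def\C{\mathbb C}
\def\R{\mathbb R}
\def\ve{\varepsilon}
\def\la{\langle}
\def\ra{\rangle}
\def\dd{\mathfrak d}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\detk}{\operatorname{det}_k}

\begin{document}

\title[$L^2$-Betti numbers of branched covers]
{On the $L^2$-Betti numbers of branched covers of hyperbolic manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the Singer conjecture for all finite covers of closed hyperbolic manifolds which are branched along totally geodesic submanifolds of codimension two.
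\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}
\label{intro}

The $L^2$-Betti numbers $b_k^{(2)}(Y)$ of a closed manifold $Y$ of dimension $m$ measure the spaces of square-integrable harmonic forms on its universal cover. According to the Singer conjecture, they vanish for $k\ne m/2$ if $Y$ is aspherical; see \cite[Chapter 11]{Lueck02}. For locally symmetric spaces of non-compact type, this is a theorem of Borel \cite{Borel85}. In variable negative curvature, the classical tool is an inequality of Donnelly and Xavier \cite{DX84}. It tests a harmonic form against a vector field $V$, and the eigenvalues of $\nabla V$ then restrict the degree of the form. The refined versions of Ballmann and Br\"uning \cite{BB01} and Ballmann and Polymerakis \cite[Section 3]{BP20} give $b_k^{(2)}(Y)=0$ if $-b^2\le K_Y\le-a^2<0$ and $(m-k-1)a>kb$. This calls for strong pinching when $k$ is close to $m/2$, and it never reaches the two middle degrees when $m$ is odd. Gromov pointed to branched covers of hyperbolic manifolds as a possible source of counterexamples; see \cite[Section 8]{Gromov93} and \cite{AOS24}. We show that there are none among them.

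Let $M$ be a closed locally symmetric space of non-compact type and $Y$ a closed manifold, both connected and of dimension $m$. We call a smooth map $\pi\colon Y\to M$ a \emph{geodesically branched cover} if, centered at any point of $Y$ and at its image, there are coordinates $(w_0,\dots,w_r)$ and $(\zeta_0,\dots,\zeta_r)$ with values in $\R^{m-2r}\times\C^r$, for some $r\ge0$, such that
\begin{align}\label{branch}
	\pi(w_0,w_1,\dots,w_r) = (w_0,w_1^{d_1},\dots,w_r^{d_r}),
\end{align}
where $d_j\ge2$ and $\{\zeta_j=0\}$ is totally geodesic, for all $1\le j\le r$.

Any finite cover branched along an embedded, closed, totally geodesic submanifold of codimension two is of this kind, with $r\le1$. If $M$ is (real) hyperbolic, these covers carry metrics of negative curvature and are therefore aspherical. The cyclic ones include the manifolds of Gromov and Thurston \cite{GT87}; see also \cite{Ham26}. The case $r\ge2$ allows the branch locus to have normal crossings.

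\begin{theo}\label{thmhyp}
If $Y$ is a geodesically branched cover of a closed hyperbolic manifold of dimension $m$, then $b_k^{(2)}(Y)=0$ for all $k\ne m/2$.
\end{theo}

The closest earlier result is due to Avramidi, Okun, and Schreve \cite{AOS24}. Using skew fields and special cube complexes, they prove the Singer conjecture for Gromov--Thurston covers whose degree is not divisible by any member of a finite set of primes, which depends on the base and the branch locus. In Theorem \ref{thmhyp}, the branching orders are arbitrary. We do not need that $M$ is arithmetic, that it contains totally geodesic hypersurfaces, that the branch locus has a wide tubular neighborhood, or that $\pi_1Y$ is residually finite. For general aspherical manifolds, the conjecture follows in dimension three from \cite{LL95} and geometrization, and a proof in dimension four is given in the recent preprint \cite{OpenAI26}.

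Other base spaces and intermediate covers can be treated as well. For a quotient $\Gamma$ of $\pi_1Y$, denote by $\bar Y\to Y$ the corresponding normal cover and by $b_k^{(2)}(Y,\Gamma)$ its $L^2$-Betti numbers.

\begin{theo}\label{thmsym}
Let $\pi\colon Y\to M$ be a geodesically branched cover and $\Gamma$ a quotient of $\pi_1Y$ through which $\pi_*\colon\pi_1Y\to\pi_1M$ factors. If $M$ is hyperbolic or $\Gamma$ is sofic, then $b_k^{(2)}(Y,\Gamma)=0$ for all $k\ne m/2$.
\end{theo}

We do not know how to remove the assumption on $\Gamma$ for general $M$. It holds for the image of $\pi_*$, and this has a consequence for ordinary rational Betti numbers.

\begin{theo}\label{thmgro}
Let $Y\to M$ be a geodesically branched cover and $(M_j)$ a tower of finite normal covers of $M$ with $\bigcap_j\pi_1M_j=\{1\}$. Then the induced covers $Y_j$ of $Y$ satisfy
\begin{align*}
	\lim_{j\to\infty}\frac{b_k(Y_j)}{\deg(M_j\to M)} = 0
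	\quad\text{for all $k\ne m/2$.}
\end{align*}
\end{theo}

As in \cite{BP20}, we produce a vector field from the geometry and control the eigenvalues of its covariant derivative up to a small error. Our vector field lives on the closed manifold $Y$ and depends on a parameter in a complex projective space. It has zeros, and we need to control eigenvalues only near these.

Let $Y$ be any closed and connected Riemannian manifold of dimension $m$ and $E\to Y$ the flat bundle associated to a complex representation of a quotient $\Gamma$ of $\pi_1Y$. Let $h$ be a Hermitian metric on $E$, in general not parallel. If $H$ is the matrix of $h$ in a parallel frame, then $\psi=H^{-1}dH$ is a well defined one-form with values in the self-adjoint endomorphisms of $E$. Let $P\to Y$ be the bundle of lines in $E$. For $p\in P$, spanned by a unit vector $v\in E_x$, define a vector $V_p\in T_xY$ and a form $A_p$ on $T_xY$ by
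\begin{align}\label{va}
	\la V_p,\xi\ra = h(v,\psi(\xi)v)
	\quad\text{and}\quad
	A_p(\xi,\eta) = h(v,(\nabla_\xi\psi)(\eta)v).
\end{align}
Here $\nabla$ is induced by the Levi-Civita connection and the flat connection. The matrix of $A_p$ in an orthonormal basis of $T_xY$ is Hermitian. If $E$ is a line bundle, then $V$ is an ordinary vector field and $A=\nabla V$.

For a Hermitian matrix $B$, let $\detk B=|\det B|$ if $B$ has exactly $k$ negative eigenvalues and $\detk B=0$ otherwise. This is a continuous function of $B$. Set
\begin{align}\label{delta}
	\delta_{k,\ve}(p) = \max\{\detk B \mid \|B-A_p\|\le\ve\}.
\end{align}
Finally, let $E_\ell$ be the $\ell$-th symmetric power of $E^*$ and $b_k^{(2)}(Y,\Gamma;E_\ell)$ the $L^2$-Betti numbers of $\bar Y$ with coefficients in $E_\ell$. We deduce Theorems \ref{thmhyp}--\ref{thmgro} from the following estimate.

\begin{theo}[Main result]\label{mainthm}
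There is a constant $c$ such that
\begin{align*}
	\limsup_{\ell\to\infty}\frac{b_k^{(2)}(Y,\Gamma;E_\ell)}{\rk E_\ell}
	\le \frac{c}{\ve^m}\int_{\{|V|\le\ve\}}\delta_{k,\ve}(p)\,dp
\end{align*}
for all $k$ and $0<\ve\le1$, where $dp$ is given by the Riemannian measure of $Y$ and the Fubini--Study measure of the fibers of $P$.
\end{theo}

If $V$ has no zeros, the right hand side vanishes for small $\ve$. This is the non-degenerate case of Bismut, Ma, and Zhang \cite{BMZ17}, who obtain a spectral gap for large $\ell$. In general, Theorem \ref{mainthm} is a Morse inequality which mixes those of Witten \cite{Witten82} and Demailly \cite{Demailly85}. We use the identity of Donnelly and Xavier to confine harmonic forms to the zeros of $V$, and there we follow the rescaling method of Berman \cite{Berman04}.

\subsection{Structure of the article}
Section \ref{secflat} explains how twisted and untwisted $L^2$-Betti numbers are related and moves the problem from $Y$ to $P$. Section \ref{secdoxa} contains our version of the Donnelly--Xavier inequality and the proof of Theorem \ref{mainthm}. The vector field for a branched cover is constructed in Section \ref{secv}, and Theorems \ref{thmhyp}--\ref{thmgro} follow in Section \ref{secapp}. Appendix \ref{apptwist} supplies the result which lets us dispense with soficity in the hyperbolic case.

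\section{Flat bundles and their symmetric powers}
\label{secflat}

Let $Y$, $\Gamma$, $E$, and $h$ be as in Theorem \ref{mainthm}, and let $N+1$ be the rank of $E$. The letter $c$ stands for positive constants which may change from line to line. They never depend on $\ell$, on $\ve$, on the point under consideration, or on the parameter $a$ introduced below.

\subsection{Twisted $L^2$-Betti numbers}
Let $F\to Y$ be the flat bundle associated to a representation $\sigma\colon\Gamma\to\GL_s(\C)$, endowed with any Hermitian metric. By definition, $b_k^{(2)}(Y,\Gamma;F)$ is the $\Gamma$-dimension of the space of square-integrable harmonic $k$-forms on $\bar Y$ with values in the lift of $F$. For a matrix $T=\sum T_\gamma\gamma$ over $\C\Gamma$, set
\begin{align}\label{twist}
	T^\sigma = \sum (T_\gamma\otimes\sigma(\gamma))\gamma.
\end{align}
Triangulate $Y$ with $n_k$ simplices of dimension $k$, and let $T_k$ be the matrices over $\C\Gamma$ of the coboundary operators of $\bar Y$. The de Rham theorem for $L^2$-cohomology \cite{Dodziuk77,Shubin98} says that
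\begin{align}\label{derham}
	b_k^{(2)}(Y,\Gamma;F) = sn_k-\rk T_k^\sigma-\rk T_{k-1}^\sigma,
\end{align}
where $\rk$ is the von Neumann rank. L\"uck asked in \cite{Lueck18} whether twisting always multiplies ranks by $s$.

\begin{thm}\label{thmtwist}
Suppose that
\begin{enumerate}
\item\label{tw1} $\Gamma$ is sofic, or that
\item\label{tw2} $\sigma$ factors through a continuous representation of the isometry group of a real hyperbolic space of dimension at least two.
\end{enumerate}
Then $\rk T^\sigma=s\rk T$ for all matrices $T$ over $\C\Gamma$. In particular,
\begin{align*}
	b_k^{(2)}(Y,\Gamma;F) = s\,b_k^{(2)}(Y,\Gamma).
\end{align*}
\end{thm}

Case \eqref{tw1} is due to Boschheidgen and Jaikin-Zapirain \cite[Theorem 1.1]{BJ22}. Case \eqref{tw2} is proved in Appendix \ref{apptwist}.

\subsection{Adapted charts}
Given $p\in P$, choose normal coordinates $x$ about its foot point and a parallel frame $(e_0,\dots,e_N)$ of $E$ which is orthonormal at $x=0$ and such that $e_0$ spans $p$. With $v(z)=(1,z)$, $z\in\C^N$, we get a chart $(x,z)\mapsto(x,[v(z)])$ centered at $p$. We call such charts \emph{adapted}. They are defined on a ball of fixed radius and form a compact family.

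Write $D_1,\dots,D_{m+N}$ for the fields $\partial/\partial x_i$ followed by the fields $\partial/\partial\bar z_\alpha$. Since $E$ is flat, they span a subbundle $\mathcal T$ of $TP\otimes\C$ which does not depend on the chart. We endow $\mathcal T$ with the Hermitian metric for which the $D_j$ are orthonormal at the center of each adapted chart, and we normalize $dp$ to be Lebesgue measure there.

Let $L\to P$ be the dual of the tautological line bundle. We will use a family of metrics on $L$. Fix an isometric embedding $Y\subseteq\R^q$ and, for $a\in\R^q$ with $|a|\le1$, let $f_a$ be the restriction of $\la a,.\ra$ to $Y$. Then
\begin{align}\label{fa}
	\nabla f_a = a^\top
	\quad\text{and}\quad
	\|\nabla^2f_a\|\le c_0|a|
\end{align}
for some $c_0\ge1$, where $a^\top$ is the tangential component of $a$. Multiply the metric of $L$ induced by $h$ with $e^{-f_a}$. In an adapted chart, the frame of $L$ dual to $v(z)$ then has square norm $e^{-\varphi}$, where
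\begin{align}\label{weight}
	\varphi(x,z) = \varphi_a(x,z) = \log\big(v(z)^*H(x)v(z)\big) + f_a(x).
\end{align}

\begin{lem}\label{lemschur}
At the center $p$ of an adapted chart, the $z$-gradient of $\varphi$ vanishes and the $x$-gradient is $V_p+a^\top$. The Hermitian matrix $C=(D_i\bar D_j\varphi(0))$ satisfies
\begin{align*}
	\detk C = \detk(A_p+\nabla^2f_a).
\end{align*}
\end{lem}

\begin{proof}
Let $H_i$ and $H_{ij}$ be the partial derivatives of $H$ at $0$. Since $H(0)=1$, the components of $V_p$ and $A_p$ are
\begin{align}\label{vacoord}
	V_i = (H_i)_{00}
	\quad\text{and}\quad
	A_{ij} = (H_{ij}-H_iH_j)_{00}.
\end{align}
The first assertion follows. At $0$, we also have $\varphi_{\bar z_\alpha z_\beta}=\delta_{\alpha\beta}$ and
\begin{align*}
	\varphi_{x_ix_j} &= (H_{ij})_{00}-(H_i)_{00}(H_j)_{00}+(\nabla^2f_a)_{ij}, \\
	\varphi_{x_iz_\alpha} &= (H_i)_{0\alpha}, \qquad
	\varphi_{\bar z_\alpha x_j} = (H_j)_{\alpha0}.
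\end{align*}
Thus the lower right block of $C$ is the identity, with Schur complement $A_p+\nabla^2f_a$.
\end{proof}

\subsection{An elliptic complex}
Let $(\theta^j)$ be the frame dual to $(D_j)$. The transition functions of $L$ are holomorphic in $z$ and independent of $x$. Hence
\begin{align*}
	\dd = \sum\theta^j\wedge D_j = d_x+\bar\partial_z
\end{align*}
is well defined on sections of $\Lambda^*\mathcal T^*\otimes L^\ell$, and $\dd^2=0$. This complex is elliptic, since no non-zero real covector vanishes on $\mathcal T$.

Lift it to the $\Gamma$-cover $\bar P$ of $P$, and let $\mathcal H_{\ell,a}$ be the space of square-integrable sections $\omega$ of degree $k$ with $\dd\omega=0$ and $\dd^*\omega=0$. Norms and adjoints always include the weight $e^{-\ell\varphi_a}$. The function
\begin{align*}
	K_{\ell,a}(p) = \sup\{|\omega(p)|^2 \mid \omega\in\mathcal H_{\ell,a},\ \|\omega\|_{L^2}\le1\}
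\end{align*}
descends to $P$. By elliptic estimates, it is upper semicontinuous in $(a,p)$ and hence measurable.

\begin{lem}\label{lemcomp}
For all $\ell\ge1$ and $|a|\le1$, we have
\begin{align*}
	b_k^{(2)}(Y,\Gamma;E_\ell) \le c\int_PK_{\ell,a}(p)\,dp.
\end{align*}
\end{lem}

\begin{proof}
The $\Gamma$-dimension of $\mathcal H_{\ell,a}$ is the integral over $P$ of the trace of the kernel of the orthogonal projection onto $\mathcal H_{\ell,a}$ along the diagonal \cite{Atiyah76}. The largest eigenvalue of this kernel at $(p,p)$ is $K_{\ell,a}(p)$. It suffices, therefore, to show that $b_k^{(2)}(Y,\Gamma;E_\ell)\le\dim_\Gamma\mathcal H_{\ell,a}$.

Let $\mathcal E$ be the Fr\'echet complex of sections over $\bar P$ which are square-integrable together with all their derivatives. The fiber of $E_\ell$ is the space of holomorphic sections of $L^\ell$ over the fiber of $P$. Hence the analogous complex $\mathcal E_0$ of $E_\ell$-valued forms on $\bar Y$ is a subcomplex of $\mathcal E$.

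Choose a finite partition of unity $(\chi_i)$ on $Y$, subordinate to open sets over which $E$ has a parallel frame. The higher cohomology of $\mathcal O(\ell)$ on $\C P^N$ vanishes. Hodge theory on $\C P^N$, with a metric independent of $x$, thus yields fiberwise operators $G_i$ over these sets, which lower the degree in $d\bar z$ by one, such that $\dd G_i+G_i\dd=1-\Pi_i$. Here $\Pi_i$ is a projection onto $E_\ell$-valued forms. With $G=\sum\chi_iG_i$, the continuous chain map
\begin{align*}
	1-\dd G-G\dd = \sum\chi_i\Pi_i-\sum d\chi_i\wedge G_i
\end{align*}
is the identity on $\mathcal E_0$ and, modulo $\mathcal E_0$, lowers the degree in $d\bar z$. Its $(N+1)$-st power is a continuous chain retraction $\mathcal E\to\mathcal E_0$.

Now let $\omega\in\mathcal E_0$ be a harmonic $k$-form on $\bar Y$ which is orthogonal to $\mathcal H_{\ell,a}$. Since $\dd\omega=0$, the forms $\dd\dd^*(\dd\dd^*+\dd^*\dd+t)^{-1}\omega$ converge to $\omega$ in $\mathcal E$ as $t\searrow0$. Applying the retraction, we see that $\omega$ is a limit of exact forms in $\mathcal E_0$, and so $\omega=0$. Thus the orthogonal projection to $\mathcal H_{\ell,a}$, which is $\Gamma$-equivariant, is injective on the harmonic $k$-forms of $\bar Y$.
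\end{proof}

\section{Vector fields and harmonic forms}
\label{secdoxa}

We estimate $K_{\ell,a}(p)$ in an adapted chart centered at a lift of $p$. The first step is the integration by parts behind \cite[Theorem 2.2]{DX84} and \cite[Section 3]{BP20}. In our situation, the weight contributes the leading term.

\begin{lem}\label{lemdx}
Let $U=\sum_{j\le m}U^j\partial/\partial x_j$ be a smooth real vector field with compact support in the chart. Then, for all $\omega\in\mathcal H_{\ell,a}$,
\begin{align*}
	\ell\,\Big|\int(U\varphi)|\omega|^2\Big|
	\le c\int\sum_j(|U^j|+|dU^j|)\,|\omega|^2.
\end{align*}
\end{lem}

\begin{proof}
If we let $U$ act by differentiating coefficients, then
\begin{align*}
	\dd i_U\omega+i_U\dd\omega = U\omega+\sum_j\dd U^j\wedge i_{D_j}\omega.
\end{align*}
The left hand side is orthogonal to $\omega$, since $\dd\omega$ and $\dd^*\omega$ vanish. Integrate $\re\la U\omega,\omega\ra_{L^2}$ by parts. The derivative of $e^{-\ell\varphi}$ produces $\frac\ell2\int(U\varphi)|\omega|^2$. In the other terms, the derivative falls on the $U^j$, on the metric of $\mathcal T$, or on the density of $dp$, and none of these depends on $\ell$.
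\end{proof}

\begin{cor}\label{cordecay}
For all sufficiently large $\ell$, all $|a|\le1$, and all $p\in P$,
\begin{align*}
	K_{\ell,a}(p) \le c\,\ell^{N+m/2}(1+|y|)^{-m-1},
	\quad\text{where $y=\sqrt\ell\,(V_p+a^\top)$.}
\end{align*}
\end{cor}

\begin{proof}
Let $\omega\in\mathcal H_{\ell,a}$ with $\|\omega\|_{L^2}\le1$. For $1\le j\le2m+2N+2$, let $B_j$ be the coordinate ball of radius $j/\sqrt\ell$ about $0$. If $y\ne0$, the derivative of $\varphi$ in the direction $y/|y|$ is at least $(|y|-c)/\sqrt\ell$ on these balls, by Lemma \ref{lemschur}. Apply Lemma \ref{lemdx} to $U=\chi y/|y|$, where $0\le\chi\le1$ is supported in $B_{j+1}$, equals one on $B_j$, and satisfies $|d\chi|\le2\sqrt\ell$. For large $|y|$, we obtain
\begin{align*}
	(1+|y|)\int_{B_j}|\omega|^2 \le c\int_{B_{j+1}}|\omega|^2,
\end{align*}
and for bounded $|y|$, this is trivial. By iteration,
\begin{align*}
	\int_{B_1}|\omega|^2 \le c(1+|y|)^{-2m-2N-1}.
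\end{align*}
Now rescale the ball of radius $\varrho=\ell^{-1/2}(1+|y|)^{-1}$ to the unit ball. Then $\ell(\varphi-\varphi(0))$ and all its derivatives are uniformly bounded. The interior estimate for $\dd+\dd^*$ gives $|\omega(p)|^2\le c\varrho^{-m-2N}\int_{B_1}|\omega|^2$, and the claim follows.
\end{proof}

Where $y$ stays bounded, the eigenvalues of $A$ decide which degree can occur.

\begin{lem}\label{lemmodel}
Let $p\in P$ and $|a|\le1$ satisfy $V_p+a^\top=0$. Then there is a continuous function $\beta\ge0$ on the tangent space of $Y$ at the foot point of $p$ with
\begin{align*}
	\int\beta(y)\,dy \le c\detk(A_p+\nabla^2f_a)
\end{align*}
such that, for any $y$ and along any sequence $\ell\to\infty$ with $|a+y/\sqrt\ell|\le1$,
\begin{align*}
	\limsup\ell^{-N-m/2}K_{\ell,a+y/\sqrt\ell}(p) \le \beta(y).
\end{align*}
\end{lem}

\begin{proof}
Write $\varphi_\ell=\varphi_{a+y/\sqrt\ell}$ and $s=(x,z)\in\R^m\times\C^N$. By Lemma \ref{lemschur}, the functions $\ell(\varphi_\ell(s/\sqrt\ell)-\varphi_\ell(0))$ converge locally smoothly to
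\begin{align*}
	\Phi(s) = \la y,x\ra+Q(s),
\end{align*}
where $Q$ is the quadratic term of the Taylor expansion of $\varphi_a$. Given $\omega_\ell\in\mathcal H_{\ell,a+y/\sqrt\ell}$ of norm at most one, view them as forms on the chart and set
\begin{align*}
	u_\ell(s) = \ell^{-(m+2N)/4}\big(e^{-\ell\varphi_\ell/2}\omega_\ell\big)(s/\sqrt\ell).
\end{align*}
Then $|u_\ell(0)|^2=\ell^{-N-m/2}|\omega_\ell(p)|^2$. By elliptic estimates, any subsequence of $(u_\ell)$ has a further subsequence which converges locally smoothly. The limit $u=\sum_{|I|=k}u_I\theta^I$ has Euclidean $L^2$-norm at most one and is annihilated by $\sum\theta^j\wedge Z_j$ and its formal adjoint, where
\begin{align*}
	Z_j = D_j+\tfrac12D_j\Phi
	\quad\text{and}\quad
	Z_j^* = -\bar D_j+\tfrac12\bar D_j\Phi.
\end{align*}
We have to bound $|u(0)|^2$.

Note that $[Z_i,Z_j]=0$ and $[Z_i,Z_j^*]=C_{ij}$, with $C$ as in Lemma \ref{lemschur}. After a constant unitary change of the frame $(\theta^j)$, the matrix $C$ is diagonal, with entries $\lambda_j$. Fix $I$, and set
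\begin{align*}
	(W_j,\mu_j) =
	\begin{cases}
	(Z_j^*,-\lambda_j) &\text{for $j\in I$,} \\
	(Z_j,\lambda_j) &\text{for $j\notin I$.}
	\end{cases}
\end{align*}
Then $[W_i,W_j]=0$ and $[W_i,W_j^*]=\mu_j\delta_{ij}$, and the Laplace equation for $u$ says that $\sum W_j^*W_ju_I=0$. For any real cutoff function $\chi$, it follows that
\begin{align*}
	\sum\|W_j(\chi u_I)\|^2 &= \sum\|[W_j,\chi]u_I\|^2, \\
	\|W_j^*(\chi u_I)\|^2 &= \|W_j(\chi u_I)\|^2+\mu_j\|\chi u_I\|^2.
\end{align*}
Suppose that $u_I\ne0$, and let $\chi\to1$ with $\|d\chi\|_\infty\to0$. We get $W_ju_I=0$ and $\mu_j\ge0$ for all $j$. If $\mu_j=0$, then also $W_j^*u_I=0$, so that $W_j-W_j^*$ and $i(W_j+W_j^*)$ annihilate $u_I$. Each of these two operators is the sum of a constant real vector field and an imaginary function, and at least one of the two vector fields is non-zero. Then $|u_I|$ is constant in that direction, which is impossible for $u_I\in L^2\setminus\{0\}$. Thus all $\mu_j$ are positive.

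In other words, $u_I=0$ unless $C$ is invertible and $I=\{j\mid\lambda_j<0\}$. If $\detk C=0$, we may therefore take $\beta=0$.

In the remaining case, there is exactly one such $I$. Let $w_j(s,\xi)$ be the Weyl symbol of $W_j$, an affine function. The real and imaginary parts of the $\sqrt{2/\mu_j}\,w_j$ are part of a system of affine symplectic coordinates. By the symplectic invariance of the Weyl calculus \cite[Theorem 18.5.9]{Hoermander}, the orthogonal projection onto $\bigcap\ker W_j$ corresponds to the ground state projection of $m+N$ harmonic oscillators and has the symbol $2^{m+N}\exp(-2\sum|w_j|^2/\mu_j)$. By ellipticity, this symbol has Gaussian decay in $\xi$, locally uniformly in $s$. The projection thus has a continuous kernel, and $|u(0)|^2$ is at most its value at $(0,0)$,
\begin{align*}
	\beta(y) = c\int\exp\Big(-2\sum|w_j(0,\xi)|^2/\mu_j\Big)\,d\xi.
\end{align*}
Before the unitary change of frame, the symbols of the $Z_j$ at $s=0$ are $i\xi_j+y_j/2$ for $j\le m$, followed by the symbols of the $\partial/\partial\bar z_\alpha$. They define a fixed real linear isomorphism from the space of all $(y,\xi)$ to $\C^{m+N}$. Unitary maps and conjugation of coordinates preserve volume. Hence
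\begin{align*}
	\int\beta(y)\,dy = c\prod\mu_j = c\detk C,
\end{align*}
and we conclude with Lemma \ref{lemschur}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mainthm}]
Let $\eta=\ve/c_0$, with $c_0$ as in \eqref{fa}, and integrate the inequality of Lemma \ref{lemcomp} over the ball $\{|a|\le\eta\}$ in $\R^q$. For each $p$, substitute
\begin{align*}
	a = a_\ell = b-V_p+y/\sqrt\ell,
\end{align*}
where $b$ is normal and $y$ is tangent to $Y$ at the foot point of $p$. Since $da=\ell^{-m/2}dy\,db$, we get
\begin{align*}
	\eta^q\ell^{-N}b_k^{(2)}(Y,\Gamma;E_\ell)
	\le c\int_P\int_{|b|\le\eta}\int_{|a_\ell|\le\eta}
	\ell^{-N-m/2}K_{\ell,a_\ell}(p)\,dy\,db\,dp.
\end{align*}
Extend the integrand by zero to all $y$. It is bounded by $c(1+|y|)^{-m-1}$, by Corollary \ref{cordecay}. By Fatou's lemma, we may therefore estimate the limit superior under the integral.

If $|b-V_p|>\eta$, the integrand vanishes for large $\ell$. Otherwise $|V_p|\le\ve$, and Lemma \ref{lemmodel} applies to $a=b-V_p$. Since $\|\nabla^2f_a\|\le\ve$, the integral of the limit superior over $y$ is then at most $c\,\delta_{k,\ve}(p)$. The integration over $b$ contributes the factor $c\,\eta^{q-m}$. The theorem follows since $\rk E_\ell\ge\ell^N/N!$.
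\end{proof}

\section{Construction of a vector field on a branched cover}
\label{secv}

Let $\pi\colon Y\to M$ be a geodesically branched cover. Let $X$ be the universal cover of $M$, $G$ its isometry group, $\mathfrak g$ the Lie algebra of $G$, and $n=\dim\mathfrak g$.

\subsection{The vector field on the base}
\label{subase}
For each $x\in X$, the Killing form and the Cartan involution at $x$ define a Hermitian product on $\mathfrak g_\C$, which depends $G$-equivariantly on $x$. Let $G$ act on $\mathfrak g_\C\otimes\C^n$ by the adjoint representation on the first factor. We obtain a flat bundle $E^M\to M$ with a Hermitian metric, and we denote the associated fields \eqref{va} by $V^M$ and $A^M$.

\begin{lem}\label{lembase}
For any $x\in M$,
\begin{enumerate}
\item\label{ba1} the form $A^M_p$ takes purely imaginary values on $T_xM$, for all $p$ over $x$;
\item\label{ba2} the image of the Fubini--Study measure under $p\mapsto V^M_p\in T_xM$ has a density, which is bounded independently of $x$.
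\end{enumerate}
\end{lem}

\begin{proof}
Lift $x$ to $X$, and identify $T_xX$ with the summand $\mathfrak p$ of the Cartan decomposition. In normal coordinates $\xi\in\mathfrak p$, the metric on the first factor has the matrix $H(\xi)=\exp(-2\ad\xi)$. Hence $H_{ij}-H_iH_j=-\frac12[H_i,H_j]$ is skew-Hermitian, and \eqref{ba1} follows from \eqref{vacoord}.

View a unit vector $v\in\mathfrak g_\C\otimes\C^n$ as an $n\times n$ matrix. Then $V^M$ has the components $\tr(H_ivv^*)$. For a standard complex Gaussian $n\times n$ matrix $g$, the density of $gg^*$ on the cone of positive matrices is proportional to $e^{-\tr}$; this is the complex Wishart distribution \cite{Goodman63}. Consequently, if $v$ is uniformly distributed on the unit sphere, then $vv^*$ is uniformly distributed on the compact convex body of non-negative matrices of trace one. The $H_i$ are traceless and linearly independent, since $\mathfrak g$ is semisimple. Thus $V^M$ is the image of $vv^*$ under a surjective affine map, defined on the Hermitian matrices of trace one. This gives a bounded density, and the bound is uniform because $X$ is homogeneous.
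\end{proof}

\subsection{The vector field near the branch locus}
\label{subranch}
Endow $Y$ with any smooth Riemannian metric, and let $E=\pi^*E^M$, with the induced flat connection and Hermitian metric. We identify corresponding fibers and view $V$ and $V^M$ as covectors. By the chain rule,
\begin{align}\label{chain}
	V = \pi^*V^M
	\quad\text{and}\quad
	A = \pi^*A^M+V^M(\nabla d\pi).
\end{align}
We work on a compact neighborhood of the center of a chart as in \eqref{branch}, on which all $|w_j|\le1$. For $0<\ve\le1$ and $1\le j\le r$, set
\begin{align}\label{scales}
	u_j = |w_j|+\ve^{1/(d_j-1)}, \quad
	\kappa_j = u_j^{d_j-1}, \quad
	\tau_j = \frac{\ve}{u_j}, \quad
	\nu_j = \max\{\kappa_j^2,\tau_j\},
\end{align}
and let $\kappa_0=\nu_0=1$. Matrices are divided into blocks according to the coordinates $w_0,\dots,w_r$.

\begin{lem}\label{lemlocal}
In the fiber of $P$ over $w$, the set $\{|V|\le\ve\}$ has measure at most $c\,\ve^m\prod\kappa_j^{-2}$. On this set, the coordinate matrix of $A$ is of the form
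\begin{align*}
	A = J+S_1+\dots+S_r+O(\ve).
\end{align*}
Here $J$ is Hermitian and purely imaginary, with $(i,j)$-block of norm at most $c\kappa_i\kappa_j$, and $S_j$ is real, symmetric, traceless, concentrated in the $(j,j)$-block, and of norm at most $c\tau_j$.
\end{lem}

\begin{proof}
Write $V^M=\la v_0,d\zeta_0\ra+\sum_{j\ge1}\re(v_jd\zeta_j)$. If $|V|\le\ve$, then
\begin{align}\label{small}
	|v_0|\le c\ve
	\quad\text{and}\quad
	|w_j|^{d_j-1}|v_j|\le c\ve
	\quad\text{for $j\ge1$.}
\end{align}
Since also $|v_j|\le c$, we get $|v_j|\le c\ve/\kappa_j$. Lemma \ref{lembase}.\ref{ba2} now yields the first assertion.

By Lemma \ref{lembase}.\ref{ba1}, $J=\pi^*A^M$ has the stated properties. In real coordinates, the second term of $A$ in \eqref{chain} is
\begin{align*}
	V^M_\alpha\,\partial_a\partial_b\pi^\alpha
	+ V^M_\alpha\,\Gamma^\alpha_{\beta\gamma}\,\partial_a\pi^\beta\partial_b\pi^\gamma
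	+ O(|V|),
\end{align*}
where the $\Gamma^\alpha_{\beta\gamma}$ are the Christoffel symbols of $M$. The first summand is the sum of the forms
\begin{align*}
	S_j = d_j(d_j-1)\re\big(v_jw_j^{d_j-2}dw_j^2\big).
\end{align*}
They are traceless and of norm at most $cu_j^{d_j-2}\ve/\kappa_j=c\tau_j$.

It remains to see that the second summand is $O(\ve)$. If $\alpha$ belongs to $\zeta_0$, this is clear from \eqref{small}. Suppose that $\alpha$ belongs to $\zeta_j$ with $j\ge1$. If $\beta$ or $\gamma$ belongs to $\zeta_j$ as well, the derivative of $\pi$ supplies a factor $|w_j|^{d_j-1}$. Otherwise $\Gamma^\alpha_{\beta\gamma}$ vanishes along $\{\zeta_j=0\}$, because this submanifold is totally geodesic, and hence $\Gamma^\alpha_{\beta\gamma}=O(|w_j|^{d_j})$. In both cases, \eqref{small} applies.
\end{proof}

The spectrum of each of the matrices $J,S_1,\dots,S_r$ is symmetric about $0$. We show next that their sum has nearly the same property, after rescaling.

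\begin{lem}\label{lemdet}
If $k\ne m/2$ and $|V_p|\le\ve$, then
\begin{align*}
	\delta_{k,\ve}(p) \le c\Big(\ve+\sum_{j=1}^re_j\Big)\prod_{j=1}^r\nu_j^2,
	\quad\text{where}\quad
	e_j = \frac{\ve+\kappa_j\sqrt{\tau_j}}{\nu_j}.
\end{align*}
\end{lem}

\begin{proof}
Let $B$ be the coordinate matrix of a Hermitian form at distance at most $\ve$ from $A_p$. Passing from an orthonormal basis to coordinates changes $\detk$ by a bounded factor only. Indicate by a hat that each $(i,j)$-block is divided by $\sqrt{\nu_i\nu_j}$. Then
\begin{align*}
	\detk B = \detk\hat B\cdot\prod\nu_j^2.
\end{align*}
By Lemma \ref{lemlocal} and since $\ve/\nu_j\le u_j\le2$, we have $\|\hat B\|\le c$.

Let $I=\{j\ge1\mid\tau_j>\kappa_j^2\}$. Let $B_0$ be the direct sum of the blocks $\hat S_j$, $j\in I$, and of the restriction of $\hat J$ to the remaining coordinates. The former are traceless $2\times2$ matrices, and the latter is the negative of its complex conjugate. Hence the spectrum of $B_0$ is symmetric about $0$.

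The difference $\hat B-B_0$ has three parts. The rescaled error term has norm at most $c(\ve+\sum\ve/\nu_j)$. For $j\notin I$, the block $\hat S_j$ has norm at most $c\tau_j/\kappa_j^2\le ce_j$. For $j\in I$, the $j$-th block row and column of $\hat J$ have norm at most $c\kappa_j/\sqrt{\tau_j}\le ce_j$. Therefore
\begin{align*}
	\|\hat B-B_0\| \le c\Big(\ve+\sum e_j\Big).
\end{align*}
Suppose that $\detk\hat B\ne0$. If all eigenvalues of $\hat B$ were larger than $\|\hat B-B_0\|$ in absolute value, then $B_0$ would be invertible with exactly $k$ negative eigenvalues. This is impossible for $k\ne m/2$. Hence $|\det\hat B|\le c\|\hat B-B_0\|$.
\end{proof}

\section{Estimating the $L^2$-Betti numbers}
\label{secapp}

We keep the notation of Section \ref{secv} and evaluate the right hand side in Theorem \ref{mainthm}.

\begin{thm}\label{thmint}
If $k\ne m/2$, then
\begin{align*}
	\lim_{\ve\to0}\frac1{\ve^m}\int_{\{|V|\le\ve\}}\delta_{k,\ve}(p)\,dp = 0.
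\end{align*}
\end{thm}

\begin{proof}
Finitely many neighborhoods as in Section \ref{subranch} cover $Y$. By Lemmas \ref{lemlocal} and \ref{lemdet}, each of them contributes at most
\begin{align*}
	c\int_{|w_1|,\dots,|w_r|\le1}\Big(\ve+\sum_{j=1}^re_j\Big)\prod_{j=1}^r\frac{\nu_j^2}{\kappa_j^2}.
\end{align*}
Quantities with index $j$ depend only on $w_j$ and $\ve$. Dropping the index, it suffices to show that the integral of $\nu^2/\kappa^2$ over the unit disc stays bounded and that the integral of $e\nu^2/\kappa^2$ tends to $0$.

For the first, we have $\nu^2/\kappa^2\le\kappa^2+\ve^2u^{-2d}$ and
\begin{align*}
	\int_{|w|\le1}\ve^2u^{-2d}
	\le c\,\ve^2\int_{\ve^{1/(d-1)}}^\infty u^{1-2d}\,du
	= \frac{c}{2d-2}.
\end{align*}
For the second, we use $\nu\le\kappa^2+\tau$ and $\tau=\ve/u$ to get
\begin{align*}
	\frac{e\nu^2}{\kappa^2}
	\le \ve+\kappa\frac{\sqrt\ve}{u^{1/2}}
	+\Big(\frac\ve\kappa\Big)^2\frac1u
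	+\frac\ve\kappa\,\frac{\sqrt\ve}{u^{3/2}}.
\end{align*}
Since $\ve\le\kappa\le c$ and $u\ge|w|$, the right hand side is bounded by the integrable function $c|w|^{-3/2}$. It tends to $0$ for each $w\ne0$, and dominated convergence finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thmhyp} and \ref{thmsym}]
The bundles $E$ and $E_\ell$ are associated to the composition of $\Gamma\to\pi_1M\subseteq G$ with continuous representations of $G$. Under either assumption of Theorem \ref{thmsym}, Theorem \ref{thmtwist} gives
\begin{align*}
	b_k^{(2)}(Y,\Gamma) = \frac{b_k^{(2)}(Y,\Gamma;E_\ell)}{\rk E_\ell}
	\quad\text{for all $\ell$.}
\end{align*}
By Theorems \ref{mainthm} and \ref{thmint}, this number vanishes for $k\ne m/2$. For Theorem \ref{thmhyp}, take $\Gamma=\pi_1Y$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmgro}]
Let $\Gamma=\pi_*(\pi_1Y)$ and $\Gamma_j=\Gamma\cap\pi_1M_j$. Then $\Gamma$ is residually finite, hence sofic. Each component of $Y_j$ is a copy of $\Gamma_j\backslash\bar Y$, so that the quotient in question equals $b_k(\Gamma_j\backslash\bar Y)/[\Gamma:\Gamma_j]$. By L\"uck's approximation theorem \cite[Chapter 13]{Lueck02}, it converges to $b_k^{(2)}(Y,\Gamma)$, and Theorem \ref{thmsym} applies.
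\end{proof}

\begin{rem}
The geometry of the branch locus enters only in Lemma \ref{lemlocal}, but some assumption on it is necessary. The double cover of $M$ branched along an unknotted sphere in a small ball is a connected sum of two copies of $M$, and its first $L^2$-Betti number is positive in every dimension.
\end{rem}

\appendix

\section{The rank of twisted matrices}
\label{apptwist}

Let $\mathcal M$ be a von Neumann algebra with a faithful normal tracial state. For a countable group $\Lambda$, let $\mathcal M_\Lambda$ be the tensor product of $\mathcal M$ with the von Neumann algebra of $\Lambda$. A matrix $T$ over the group ring $\mathcal M[\Lambda]\subseteq\mathcal M_\Lambda$ has a von Neumann rank, and we define $T^\sigma$ as in \eqref{twist}. Recall that trace-preserving $*$-homomorphisms preserve ranks.

A group is \emph{poly-free} if it has a finite subnormal series with free quotients, of any rank. This property passes to subgroups.

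\begin{thm}\label{thmpoly}
If $\Lambda$ is poly-free and $\sigma\colon\Lambda\to\GL_s(\C)$ is a representation, then $\rk T^\sigma=s\rk T$ for all matrices $T$ over $\mathcal M[\Lambda]$.
\end{thm}

For $\mathcal M=\C$, this is contained in the result of Kielak and Sun on locally indicable groups \cite{KS21}, but we need arbitrary $\mathcal M$. Formula \eqref{excess} below is modeled on Friedman's maximum excess of a sheaf on a graph \cite{Friedman15}, and its proof is related to Linnell's use of the Cayley tree \cite{Linnell93}. The third step is a variant of the Harder--Narasimhan filtration.

\begin{proof}
The assertion is clear for the trivial group. By induction, we may assume that it holds for a normal subgroup $K$ of $\Lambda$ with free quotient. Since $T$ involves only finitely many group elements, we may also assume that $\Lambda=K\rtimes F$, where $F$ is freely generated by $t_1,\dots,t_r$, $r\ge1$. Set $R=\mathcal M[K]$ and
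\begin{align*}
	H = L^2(\mathcal M_K)\otimes\C^s
	\subseteq \mathcal H = L^2(\mathcal M_\Lambda)\otimes\C^s
	= \bigoplus_{w\in F}Hw.
\end{align*}
Let $\mathcal M[\Lambda]$ act on $\mathcal H$ from the left, twisted by $\sigma$, and $\mathcal M_\Lambda$ from the right, without twist. We show that the dimension of the kernel of $T$ for this action is the same for all representations $\sigma$ of dimension $s$. Comparison with the trivial representation then proves the theorem.

The entries of $T$ are left $R$-linear combinations of words in the $t_i^{\pm1}$. In the equation $Tu=0$, introduce a new unknown for $wu$, for each terminal segment $w$ of one of these words. This identifies the kernel of $T$ with
\begin{align*}
	\mathcal K = \{u\in\mathcal H^n \mid \text{$P_iu=t_iQ_iu$ for $1\le i\le r$}\},
\end{align*}
where the $P_i$ and $Q_i$ are matrices over $R$ which do not depend on $\sigma$. (Equations which involve no $t_i$ correspond to zero rows of $Q_1$.) The map $\alpha_i(h)=t_iht_i^{-1}$ is a bounded automorphism of $H$, which is semilinear for the actions of $R$ and $\mathcal M_K$ with respect to conjugation by $t_i$. For $u=\sum u_ww$ with $u_w\in H^n$, the equations of $\mathcal K$ read
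\begin{align}\label{edge}
	P_iu_{t_iw} = \alpha_i(Q_iu_w).
\end{align}

By a \emph{submodule} of $H^n$ we mean a closed right $\mathcal M_K$-submodule, and sums and images are tacitly replaced by their closures. The usual rules of linear algebra then hold, as one sees by passing to the algebra of affiliated operators \cite[Chapter 8]{Lueck02}. The dimension is faithful, continuous along monotone sequences, and invariant under the $\alpha_i$. For a submodule $U\subseteq H^n$, set
\begin{align*}
	U_i = P_iU+\alpha_i(Q_iU)
	\quad\text{and}\quad
	\chi(U) = \dim U-\sum\dim U_i.
\end{align*}

\emph{Step 1.} We claim that
\begin{align}\label{excess}
	\dim\mathcal K = \max_U\chi(U).
\end{align}
The $\mathcal M_\Lambda$-module $\hat U=\bigoplus_wUw$ has the same dimension as $U$, and $\Delta=(P_i-t_iQ_i)_i$ maps $\hat U$ to $\bigoplus\hat U_i$. Hence $\dim\mathcal K\ge\chi(U)$.

Now let $U$ be the closure of $\{u_w\mid u\in\mathcal K\}$. It does not depend on $w$, since $\mathcal K$ is invariant under $F$ from the right. Thus $\mathcal K\subseteq\hat U$. Consider the tree with vertex set $F$ and edges $\{w,t_iw\}$, and fix one such edge. Given $u\in\mathcal K$, replace its components on the side of $w$ by zero. The image of the resulting element of $\hat U$ under $\Delta$ has only one component which may be non-zero, namely \eqref{edge}. As $u$ varies, these vectors are dense both in $P_iU$ and in $\alpha_i(Q_iU)$, hence in $U_i$. Therefore $\Delta\colon\hat U\to\bigoplus\hat U_i$ has dense image, and $\dim\mathcal K=\chi(U)$.

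\emph{Step 2.} Call a submodule of a power of $H$ \emph{algebraic} if it is of the form $B(\ker C)$, for matrices $B$ and $C$ over $R$. This class is stable under finite sums and intersections, under images and preimages by matrices over $R$, and under the $\alpha_i^{\pm1}$. In each case, matrices describing the result are obtained from the given ones by a rule which does not involve $\sigma$. Moreover,
\begin{align*}
	\dim B(\ker C) = \dim\ker C-\dim(\ker B\cap\ker C)
\end{align*}
is independent of $\sigma$, by the induction hypothesis. Hence so is the supremum of $\chi$ over algebraic submodules. It remains to show that this supremum equals the maximum in \eqref{excess}.

\emph{Step 3.} Let $\mathcal L$ be the closure of the class of algebraic submodules with respect to the distance $\dim(D+D')-\dim(D\cap D')$. The operations in Step 2 and the function $\chi$ are continuous for this distance. Hence $\mathcal L$ is stable under these operations and under limits of monotone sequences.

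For any submodule $U$ of any $H^n$ and $0\le\theta\le1$, consider
\begin{align*}
	g_U(D) = \dim(D\cap U)-\theta\dim D
\end{align*}
on the members $D\subseteq H^n$ of $\mathcal L$, and let $g(\theta)$ be its supremum. We have
\begin{align}\label{super}
	g_U(D+D')+g_U(D\cap D') \ge g_U(D)+g_U(D').
\end{align}
If $g_U(D_j)\ge g(\theta)-2^{-j}$, then \eqref{super} shows that the supremum is attained at $\bigcap_i\sum_{j\ge i}D_j$. It also shows that sums of maximizers are maximizers, so that there is a largest maximizer $U^\theta$. The function $g$ is convex and Lipschitz, with $g(0)=\dim U$ and $g(1)=0$, and $g'(\theta)=-\dim U^\theta$ wherever the derivative exists. Hence
\begin{align}\label{mean}
	\int_0^1\dim U^\theta\,d\theta = \dim U.
\end{align}

Let $B$ be a matrix over $R$ with $BU\subseteq W$. Write $D=U^\theta$, $D'=W^\theta$, and $D_0=D\cap B^{-1}D'$. Then $B$ identifies $D/D_0$ with $(BD+D')/D'$ and embeds $(D\cap U)/(D_0\cap U)$ into $((BD+D')\cap W)/(D'\cap W)$. Therefore
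\begin{align*}
	g_W(BD+D')-g_W(D') \ge g_U(D)-g_U(D_0) \ge 0.
\end{align*}
Since $D'$ is the largest maximizer, we conclude that $BU^\theta\subseteq W^\theta$. Furthermore, $U\mapsto U^\theta$ commutes with the $\alpha_i$. It follows that $(U^\theta)_i\subseteq(U_i)^\theta$, and so
\begin{align*}
	\chi(U^\theta) \ge \dim U^\theta-\sum\dim(U_i)^\theta.
\end{align*}
By \eqref{mean}, the right hand side has mean value $\chi(U)$. Thus $\chi(U^\theta)\ge\chi(U)$ for some $\theta$. Since $U^\theta$ is a limit of algebraic submodules, the proof is complete.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmtwist}.\ref{tw2}]
Let $G$ be the isometry group of the hyperbolic space. Changing notation, write the given representation as $\sigma\circ\rho$, where $\rho\colon\Gamma\to G$ is a homomorphism and $\sigma\colon G\to\GL_s(\C)$ is continuous.

The group $G$ contains cocompact arithmetic lattices of simplest type. By \cite{BHW11,HW12}, these are virtually special, and therefore some cocompact lattice $\Lambda$ of $G$ embeds into a finitely generated right-angled Artin group \cite{HW08}. Such an Artin group is poly-free. Indeed, it is an HNN extension with any one of its generators as stable letter, and the kernel of the retraction which kills this generator acts freely on the Bass--Serre tree. Hence $\Lambda$ is poly-free.

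We pass from $\Gamma$ to $\Lambda$ by means of the usual induction cocycle. Via $\rho$, the group $\Gamma$ acts on $\Omega=G/\Lambda$, preserving a probability measure. Choose a Borel section $b\colon\Omega\to G$ with relatively compact image. Then
\begin{align*}
	\lambda(\gamma,x) = b(\gamma x)^{-1}\rho(\gamma)b(x) \in \Lambda
\end{align*}
is a cocycle, which takes finitely many values for each $\gamma$. Let $e_{\gamma,\lambda}$ be the characteristic function of $\{x\mid\lambda(\gamma,x)=\lambda\}$. Let $\mathcal M=L^\infty(\Omega)\rtimes\Gamma$, with its canonical trace and canonical unitaries $u_\gamma$, and set
\begin{align*}
	\iota(\gamma) = \sum_\lambda u_\gamma e_{\gamma,\lambda}\,\lambda \in \mathcal M[\Lambda].
\end{align*}
By the cocycle identity, $\iota$ is a homomorphism into the unitary group. The trace of $\iota(\gamma)$ vanishes for $\gamma\ne1$. Thus $\iota$ extends to a trace-preserving $*$-homomorphism on $\C\Gamma$.

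The matrix $S=\sigma\circ b$ is invertible over $L^\infty(\Omega)$, and the definition of the cocycle gives
\begin{align*}
	\iota(\gamma)^\sigma = S^{-1}\sigma(\rho(\gamma))\iota(\gamma)S.
\end{align*}
Hence $\iota(T)^\sigma$ and $\iota(T^{\sigma\circ\rho})$ differ by invertible factors, for any matrix $T$ over $\C\Gamma$. By Theorem \ref{thmpoly},
\begin{align*}
	\rk T^{\sigma\circ\rho} = \rk\iota(T)^\sigma = s\rk\iota(T) = s\rk T.
\end{align*}
The assertion on $L^2$-Betti numbers now follows from \eqref{derham}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Atiyah76}
M.~F. Atiyah, \emph{Elliptic operators, discrete groups and von Neumann algebras}, Ast\'erisque \textbf{32--33} (1976), 43--72.

\bibitem{AOS24}
G.~Avramidi, B.~Okun, and K.~Schreve, \emph{$L^2$-Betti numbers of branched covers of hyperbolic manifolds}, arXiv:2412.09508.

\bibitem{BB01}
W.~Ballmann and J.~Br\"uning, \emph{On the spectral theory of manifolds with cusps}, J. Math. Pures Appl. \textbf{80} (2001), 593--625.

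\bibitem{BP20}
W.~Ballmann and P.~Polymerakis, \emph{On the differential form spectrum of geometrically finite orbifolds}, arXiv preprint, November 2020.

\bibitem{BHW11}
N.~Bergeron, F.~Haglund, and D.~T. Wise, \emph{Hyperplane sections in arithmetic hyperbolic manifolds}, J. Lond. Math. Soc. \textbf{83} (2011), 431--448.

\bibitem{Berman04}
R.~Berman, \emph{Bergman kernels and local holomorphic Morse inequalities}, Math. Z. \textbf{248} (2004), 325--344.

\bibitem{BMZ17}
J.-M. Bismut, X.~Ma, and W.~Zhang, \emph{Asymptotic torsion and Toeplitz operators}, J. Inst. Math. Jussieu \textbf{16} (2017), 223--349.

\bibitem{Borel85}
A.~Borel, \emph{The $L^2$-cohomology of negatively curved Riemannian symmetric spaces}, Ann. Acad. Sci. Fenn. Ser. A I Math. \textbf{10} (1985), 95--105.

\bibitem{BJ22}
J.~Boschheidgen and A.~Jaikin-Zapirain, \emph{Twisted $L^2$-Betti numbers for sofic groups}, arXiv:2201.03268.

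\bibitem{Demailly85}
J.-P. Demailly, \emph{Champs magn\'etiques et in\'egalit\'es de Morse pour la $d''$-cohomologie}, Ann. Inst. Fourier \textbf{35} (1985), 189--229.

\bibitem{Dodziuk77}
J.~Dodziuk, \emph{De Rham--Hodge theory for $L^2$-cohomology of infinite coverings}, Topology \textbf{16} (1977), 157--165.

\bibitem{DX84}
H.~Donnelly and F.~Xavier, \emph{On the differential form spectrum of negatively curved Riemannian manifolds}, Amer. J. Math. \textbf{106} (1984), 169--185.

\bibitem{Friedman15}
J.~Friedman, \emph{Sheaves on graphs, their homological invariants, and a proof of the Hanna Neumann conjecture}, Mem. Amer. Math. Soc. \textbf{233} (2015).

\bibitem{Goodman63}
N.~R. Goodman, \emph{Statistical analysis based on a certain multivariate complex Gaussian distribution}, Ann. Math. Statist. \textbf{34} (1963), 152--177.

\bibitem{Gromov93}
M.~Gromov, \emph{Asymptotic invariants of infinite groups}, London Math. Soc. Lecture Note Ser. 182, Cambridge University Press, 1993.

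\bibitem{GT87}
M.~Gromov and W.~Thurston, \emph{Pinching constants for hyperbolic manifolds}, Invent. Math. \textbf{89} (1987), 1--12.

\bibitem{HW08}
F.~Haglund and D.~T. Wise, \emph{Special cube complexes}, Geom. Funct. Anal. \textbf{17} (2008), 1551--1620.

\bibitem{HW12}
F.~Haglund and D.~T. Wise, \emph{A combination theorem for special cube complexes}, Ann. of Math. \textbf{176} (2012), 1427--1482.

\bibitem{Ham26}
U.~Hamenst\"adt, \emph{The geometry of branched coverings of hyperbolic manifolds}, arXiv:2605.01027.

\bibitem{Hoermander}
L.~H\"ormander, \emph{The analysis of linear partial differential operators III}, Springer, 1985.

\bibitem{KS21}
D.~Kielak and B.~Sun, \emph{Agrarian and $\ell^2$-Betti numbers of locally indicable groups, with a twist}, arXiv:2112.07394.

\bibitem{Linnell93}
P.~A. Linnell, \emph{Division rings and group von Neumann algebras}, Forum Math. \textbf{5} (1993), 561--576.

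\bibitem{LL95}
J.~Lott and W.~L\"uck, \emph{$L^2$-topological invariants of $3$-manifolds}, Invent. Math. \textbf{120} (1995), 15--60.

\bibitem{Lueck02}
W.~L\"uck, \emph{$L^2$-invariants: theory and applications to geometry and $K$-theory}, Springer, 2002.

\bibitem{Lueck18}
W.~L\"uck, \emph{Twisting $L^2$-invariants with finite-dimensional representations}, J. Topol. Anal. \textbf{10} (2018), 723--816.

\bibitem{OpenAI26}
OpenAI, \emph{The Singer conjecture in dimension four}, preprint, September 2026, github.com/openai/math.

\bibitem{Shubin98}
M.~A. Shubin, \emph{De Rham theorem for extended $L^2$-cohomology}, Amer. Math. Soc. Transl. Ser. 2 \textbf{184} (1998), 217--231.

\bibitem{Witten82}
E.~Witten, \emph{Supersymmetry and Morse theory}, J. Differential Geom. \textbf{17} (1982), 661--692.

\end{thebibliography}

\end{document}
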